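# The Gross–Kudla conjecture for central derivatives of triple product L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gross and Kudla conjectured in 1992 that the central derivative of the triple product $L$-function of three weight two newforms is, up to an explicit period, the Beilinson–Bloch height of a diagonal cycle. We prove this over $\mathbb Q$, for modular curves and Shimura curves, with no restriction on ramification. Following an idea of Li and Liu, we do not compute the local heights at bad primes. We show that they vanish after Hecke localization.

## 1. Results

Let $\sigma=\sigma_1\otimes\sigma_2\otimes\sigma_3$, where the $\sigma_i$ are the unitary cuspidal representations of $\mathrm{GL}_2(\mathbb A)$ attached to three newforms of weight 2. Assume that the product of their central characters is trivial. Let $L(s,\sigma)$ be the triple product $L$-function, and put $L(s,\mathrm{Ad})=\prod_i L(s,\sigma_i,\mathrm{Ad})$. All Euler products run over finite primes, and a superscript $S$ omits the primes in $S$.

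The local root numbers satisfy $\varepsilon_v=\pm1$ and $\varepsilon_\infty=-1$. **Assume $\prod_v\varepsilon_v=-1$.** Let $B$ be the indefinite quaternion algebra ramified at $\Sigma=\{p:\varepsilon_p=-1\}$, with reduced norm $Q$ and a maximal order $O$. The case $B=M_2(\mathbb Q)$ is allowed. Let $\Pi=\otimes_p\Pi_p$ be the Jacquet–Langlands transfer of $\sigma$ to $(B_f^\times)^3$, where $B_f=B\otimes\mathbb A_f$.

For a compact open $U\subset B_f^\times$, let $X_U/\mathbb Q$ be the compactified Shimura curve, and put
$$M_U=\frac1{4\pi}\int_{X_U(\mathbb C)}\frac{dx\,dy}{y^2}.$$
The Hodge class splits the motive of $X_U$ as $h^0\oplus h^1\oplus h^2$, compatibly with Hecke correspondences. Let $\Delta_\sigma\in \mathrm{CH}^2(X_U^3)_{\mathbb C}$ be the projection of the small diagonal $\Delta$ to the $\sigma$-isotypic part of $(h^1)^{\otimes3}$. This is the $\sigma$-part of the Gross–Kudla–Schoen cycle. It is homologically trivial.

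A compactly supported bi-$U^3$-invariant function $f$ acts on cycles by pull-back along $y\mapsto\sum_{g\bmod U^3}f(g)\,yg$. It acts on $\Pi^{U^3}$ by $\Pi[f]=\sum_{g\bmod U^3} f(g)\Pi(g)$, which we extend by zero on the orthogonal complement. With the measure of §2, put
$$J_p(f_p)=\int_{\mathbb Q_p^\times\backslash B_p^\times}\operatorname{tr}\big(\Pi_p(x,x,x)\,\Pi_p[f_p]\big)\,dx .$$

**Theorem 1.** *Let $S\supset\Sigma$ be a finite set of primes outside which $\sigma$ is unramified. Let $U=\prod U_p$ and $f=\otimes f_p$, where $U_p=O_p^\times$ and $f_p$ is the unit element for $p\notin S$. Then the Beilinson–Bloch height over $\mathbb Q$ satisfies*
$$\langle f\Delta_\sigma,\Delta_\sigma\rangle=\frac{\pi^2\zeta^S(2)}{M_U}\,\frac{(L^S)'(\frac12,\sigma)}{L^S(1,\mathrm{Ad})}\prod_{p\in S}J_p(f_p).$$

**Corollary 2 (the Gross–Kudla conjecture).** *Let $F_1,F_2,F_3$ be normalized newforms on $\Gamma_0(N)$, where $N$ is a product of $k$ distinct primes, and let the sign be $-1$. Let $U$ come from an Eichler order of reduced discriminant $N$ in $B$. Put $\|\omega_i\|^2=8\pi^2\int_{X_0(N)(\mathbb C)}|F_i|^2dx\,dy$. Then*
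$$L'(\tfrac12,\sigma)=\frac{\|\omega_1\|^2\|\omega_2\|^2\|\omega_3\|^2}{2\pi N\,2^k}\,\langle\Delta_\sigma,\Delta_\sigma\rangle .$$

**Corollary 3.** *For $U$ small enough, $L'(\frac12,\sigma)\ne0$ if and only if $\langle\Delta_\sigma,\Delta_\sigma\rangle\neq0$. In particular, let $E_1,E_2,E_3$ be any elliptic curves over $\mathbb Q$ whose triple product $L$-function has a simple zero at the centre. Then the $h^1\otimes h^1\otimes h^1$ part of $\mathrm{CH}^2(E_1\times E_2\times E_3)_{\mathbb Q}$ is nonzero, as Beilinson and Bloch predict.*

### Previous work

Gross and Kudla [GK, Conjecture 13.2] proved the analogous formula for central values, which Ichino [Ic] generalized. Gross and Schoen [GS] constructed the height. Gross and Keating [GKe] computed the intersection numbers at good primes.

The best previous result I know is in the unpublished manuscript of Yuan, S. Zhang and W. Zhang [YZZ2]. They formulated the general conjecture over totally real fields and proved it "in some special cases"; I rely here on the account in [ZW, §3.3]. A generalization by Liu, Yuan, Zhang and Zhang has been announced (see [BS]), but I know of no written account. Chen and Zhu [CZ] recently proved the full arithmetic Siegel–Weil formula for the product of two modular curves of level one, where there are no weight two cusp forms.

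What is new here is the exact formula with **no hypothesis on ramification**. Base fields other than $\mathbb Q$ are not treated. No result of [YZZ2] is assumed.

### Method

The proof adapts the method that Li and Liu [LL] introduced for the arithmetic inner product formula on unitary groups. It has three parts:

1. Choose test functions with regular support.
2. Remove the contribution of bad fibres by Hecke operators that do not kill $\sigma$.
3. Compare archimedean Green functions only after integrating against a cusp form.

In our setting one Hecke operator removes the ordinary components and the cusps. What remains at a bad prime is a sum of trilinear periods on a definite quaternion algebra, and these vanish on $\sigma$ because of a local sign. The comparison with an Eisenstein series follows [GK, Ku, YZZ2]. The use of multiplicity one and of a nearby quaternion algebra follows [YZZ1].

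## 2. Conventions and two quoted results

Let $\psi$ be the standard character of $\mathbb A/\mathbb Q$. A quaternion algebra $A$ over $\mathbb Q_v$ carries the measure $dx$ that is self-dual for $\psi(\operatorname{tr}x\bar y)$. We use $dx/dQ$ on $A^1$ (in particular on $\mathrm{SL}_2$), $dx/|Q(x)|^2$ on $A^\times$, and $d^\times a=da/|a|$ on $\mathbb Q_v^\times$.

Both $O_p^1$ and $\mathbb Z_p^\times\backslash O_p^\times$ then have volume $1-p^{-2}$ for $p\notin\Sigma$, and $(1-p^{-2})/(p-1)$ for $p\in\Sigma$. For Hamilton's quaternions $\mathbb H$, both $\mathbb H^1$ and $\mathbb R^\times\backslash\mathbb H^\times$ have volume $4\pi^2$. The upper half-plane is denoted $\mathfrak h$.

**(A) Trilinear forms** [Pr, Lo]. The transfer of $\sigma_p$ to $(A^\times)^3$ has a nonzero $A^\times$-invariant linear form exactly when $A\cong B_p$. That form is unique up to a scalar. Since $\sigma_p$ is tempered, $J_p$ converges and is not identically zero [SV, Theorem 6.4.1]. For unramified data, $J_p=\zeta_p(2)L_p(\frac12,\sigma)/L_p(1,\mathrm{Ad})$ [Ic].

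**(B) Heights** [GS, Z1, Z2]. A homologically trivial 1-cycle on a product of three curves has a *flat* extension, with rational coefficients, to a regular model. Flat means orthogonal to all vertical surfaces. By alterations and the projection formula, existence does not depend on the model. The resulting height pairing is adjoint for correspondences, and we extend it sesquilinearly.

For cycles $Z,Z'$ with disjoint supports, the height is a sum of local terms.

- At $\infty$ the term is $\frac12\int_{Z'(\mathbb C)}g$, where $dd^cg+\delta_Z=0$.
- At $p$ it is $(\tilde Z\cdot\tilde Z')\log p/[K:\breve{\mathbb Q}_p]$. Here $\tilde Z,\tilde Z'$ are extensions to any regular projective model over $O_K$, and $\tilde Z'$ is flat.

Intersection numbers are Euler characteristics of derived tensor products; see [LL, Appendix B].

Further quoted results, labelled (C), (D), (E), are stated where they are used.

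## 3. The test function and the plan of the proof

By (A) we may enlarge $S$, so assume $2,3\in S$.

**Lemma 3.1.** *It suffices to prove Theorem 1 for one pair $(U,f)$ with $\prod_{p\in S}J_p(f_p)\neq0$.*

*Proof.* Let $q:X_{U'}\to X_U$ have degree $d$. Then $M_{U'}=dM_U$ and $q_*\Delta_{U'}=d\Delta_U$. The element of level $U'$ with the same operator as $f$ acts by $d^{-3}q^*fq_*$. Hence $M_U\langle f\Delta_\sigma,\Delta_\sigma\rangle$ depends only on $\Pi[f]\in\Pi_S\otimes\Pi_S^\vee$.

The system $(\Delta_U/M_U)_U$ is fixed by the diagonal action of $B_f^\times$. So this linear form is $B_S^\times$-invariant in each variable. By (A) it is a constant multiple of $\prod J_p$. ∎

For a triple $b$ of quaternions put $T(b)=(\frac12\operatorname{tr}b_i\bar b_j)_{i,j}$. Call $b$ *regular* if $\det T(b)\neq0$. The next lemma is the analogue of [LL, Proposition 3.13].

**Lemma 3.2.** *There is a locally constant function $f_p$ with $J_p(f_p)\neq0$ that is supported on regular triples in $(O_p^\times)^3$ and is bi-invariant under the diagonal $O_p^\times$.*

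*Proof.* By (A), $J_p(f_p)=c\sum_e l(\Pi_p[f_p]e)\overline{l(e)}$, where $c\ne0$, $l$ is the invariant form, and $e$ runs over an orthonormal basis. So $J_p$ is nonzero on the characteristic function of every small open subgroup.

We claim that, as a distribution on $(O_p^\times)^3$, $J_p$ is given by an integrable function. If $\Theta_i$ are the three characters, it suffices to show
$$\int_{\mathbb Q_p^\times\backslash B_p^\times}\prod_i\Big(\int_{O_p^\times}|\Theta_i(xy)|\,dy\Big)dx<\infty .$$
This is clear for $p\in\Sigma$. Otherwise, tempered characters of $\mathrm{GL}_2$ satisfy
$$|\Theta_i(y)|\ll|\det y|^{1/2}\,|(\operatorname{tr}y)^2-4\det y|^{-1/2}.$$
Take $x=\operatorname{diag}(1,p^k)$ with $k\ge1$. The map $y\mapsto(\operatorname{tr}xy,\det y)$ is submersive modulo $p$, so the inner integral is
$$\ll p^{-k/2}\sup_{c\in p^k\mathbb Z_p^\times}\int_{\mathbb Z_p}|u^2-4c|^{-1/2}du\ll kp^{-k/2}.$$
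It is finite for $k=0$. The double coset of $x$ has volume $O(p^k)$, and the claim follows.

The regular triples have full measure, and they are exhausted by the compact open sets $|\det T|\ge p^{-k}$. Truncate to such a set and average over the diagonal. ∎

Fix these $f_p$. Take $N=\prod_{p\in S}p^{n_p}$ with all $n_p\ge2$ so large that $f$ factors through $(O/N)^3$. Let $U$ be the principal congruence subgroup of level $N$. Write $X=X_U$, $M=M_U$, and $f=\sum_xf(x)\,x$, where each $x\in((O/N)^\times)^3$ acts as an automorphism of $X^3$.

For $x$ in the support of $f$ and $p\in S$, regularity has two consequences.

**(R1)** Every triple $y\in xU_p^3$ is linearly independent. Hence $y_1^{-1}y_2$ and $y_1^{-1}y_3$ do not commute.

**(R2)** If $p\notin\Sigma$, no point of $\mathbb P^1(\mathbb Z/p^{n_p})$ has the same image under $x_1,x_2,x_3$.

Indeed, if (R2) failed, some $y\in xU_p^3$ would lie in $\{b:bL\subset L'\}$ for two lines $L,L'$. That three-dimensional quadratic space is degenerate.

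The curve $X$ has $c_N=\#(\mathbb Z/N)^\times$ geometric components, permuted transitively by $O_S^\times$. Put $\rho=c_N/N$ and $\mu=\operatorname{vol}U_S$. Since $B^1$ has Tamagawa number 1,
$$M=\frac{c_N}{4\pi^2\operatorname{vol}U^1}=\frac{\rho\,\zeta^S(2)}{4\pi^2\mu}.\tag{3.1}$$

### Hecke operators

For $n>0$ prime to $N$, let $\mathsf T_n$ be the usual Hecke operator away from $S$. For a triple $m$ of such integers put $\mathsf T_m=\otimes_i\mathsf T_{m_i}$, and let $\lambda_\sigma(m)$ be its eigenvalue on $\sigma$. For $\tau\in\mathfrak h^3$ put $v_i=\operatorname{Im}\tau_i$ and $q^m=e^{2\pi i\sum m_i\tau_i}$. Set
$$\varphi_\sigma(\tau)=\sum_m\lambda_\sigma(m)q^m .$$
This is a product of three weight two cusp forms. Let $(F,\varphi_\sigma)$ be the mean value of $F\bar\varphi_\sigma(v_1v_2v_3)^2$ over a product of fundamental domains for a small congruence subgroup. Forms $\varphi_{\sigma'}$ with other Hecke eigenvalues are orthogonal to $\varphi_\sigma$.

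In §5 we attach to $f$ a nonholomorphic modular form $\mathcal E$ of weight $(2,2,2)$. Choose a multiple $N'$ of $N$ such that $\mathcal E$ and $\varphi_\sigma$ have level $\Gamma_1(N')^3$. Choose a prime $\ell\equiv1\pmod{N'}$ and put
$$t=\mathsf T_\ell-\ell-1,\qquad \mathbf t=t\otimes t\otimes t .$$
The operator $t$ is self-adjoint and kills $h^0$, $h^2$ and every cusp. The eigenvalue $\mathbf t(\sigma)$ is real and nonzero. We have a finite spectral expansion
$$I(m):=\langle\mathbf t\,\mathsf T_mf\Delta,\ \mathbf t\Delta\rangle=\sum_{\sigma'}\mathbf t(\sigma')^2\lambda_{\sigma'}(m)\langle f\Delta_{\sigma'},\Delta_{\sigma'}\rangle .\tag{3.2}$$

Let $Z_i(n)\subset X\times X$ be the correspondence $\mathsf T_nx_i$. A non-cuspidal point of $\bigcap_iZ_i(m_i)$ gives three isogenies between the same two elliptic curves, or abelian surfaces with $O$-action. They are linearly independent by (R1), which is possible only at a supersingular point. Cusps are excluded by (R2), since a cusp determines a point of $\mathbb P^1(\mathbb Z/p^{n_p})$ that $\mathsf T_n$ preserves. By (R1), no two of the $Z_i$ share a component.

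Thus the two cycles in (3.2) are disjoint, and $I(m)=\sum_vI_v(m)$ is a sum of local heights. We prove three statements.

**Proposition A.** *For $p\in S$, the series $\sum_mI_p(m)q^m$ is a modular form orthogonal to $\varphi_\sigma$.*

**Proposition B.** *The function $M^2\mathbf t^2\mathcal E+\sum_m\big(I_\infty(m)+\sum_{p\notin S}I_p(m)\big)q^m$ is orthogonal to $\varphi_\sigma$.*

**Proposition C.**
$$\frac{(\mathcal E,\varphi_\sigma)}{(\varphi_\sigma,\varphi_\sigma)}=-\frac{\pi^2\zeta^S(2)}{M^3}\,\frac{(L^S)'(\frac12,\sigma)}{L^S(1,\mathrm{Ad})}\prod_{p\in S}J_p(f_p).$$

*Proof of Theorem 1.* Propositions A and B, with (3.2), give
$$\mathbf t(\sigma)^2\langle f\Delta_\sigma,\Delta_\sigma\rangle(\varphi_\sigma,\varphi_\sigma)=-M^2\mathbf t(\sigma)^2(\mathcal E,\varphi_\sigma).$$
Apply Proposition C and Lemma 3.1. ∎

## 4. Bad primes: proof of Proposition A

Fix $p\in S$ and $n=n_p$. Let $B'$ be the definite quaternion algebra that differs from $B$ exactly at $p$ and $\infty$, and put $G'=B'^\times$. Let $\mathbb T$ be the spherical Hecke algebra of $(B_f^\times)^3$ away from $S$.

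Call a linear form on $\mathbb T$ *negligible* if it is a finite combination of eigencharacters of automorphic representations of $G'^3$, trivial at infinity, all different from the eigencharacter of $\sigma$. If $\Lambda$ is negligible, then $\sum\Lambda(\mathsf T_m)q^m$ is a modular form orthogonal to $\varphi_\sigma$. (One-dimensional factors contribute Eisenstein series.)

Put $\mathcal D=G'(\mathbb A_f^p)\cdot(U^p)^3$, with $G'$ embedded diagonally.

**Lemma 4.1.** *For $F\in C_c^\infty(G'_p\backslash G_p'^3)$ and $h\in G'(\mathbb A_f^p)^3$, the following form on $\mathbb T$ is negligible:*
$$a\longmapsto\sum_{g\bmod (U^S)^3}a(g)\sum_{\gamma\in G'(\mathbb Q)\backslash G'(\mathbb Q)^3}F(\gamma)\,1_{\mathcal D}(\gamma hg).\tag{4.1}$$

*Proof.* The function $P(g)=\sum_\gamma F(\gamma g_p)1_{\mathcal D}(\gamma g^p)$ is an automorphic form on the compact space $(G'(\mathbb Q)\backslash G'(\mathbb A_f))^3$. The expression (4.1) is a value of $aP$.

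By unfolding, $P$ is orthogonal to every representation whose diagonal period vanishes. A representation with the eigencharacter of $\sigma$ is the transfer of $\sigma$, by strong multiplicity one. Its period vanishes by (A), because $B'_p\not\cong B_p$. ∎

### Models

Let $K/\breve{\mathbb Q}_p$ be finite and contain the $p^n$-th roots of unity. Normalize in $X_K$ the standard model with maximal level at $p$. We use the following facts about this model [KM, Ca, BC, RZ, Fa].

**(C1)** For $p\notin\Sigma$ it is smooth outside the supersingular points. In each connected component, the components of the special fibre, called *ordinary*, are labelled bijectively by $\mathbb P^1(\mathbb Z/p^n)$. The labels are $O_p^\times$-equivariant and are preserved by Hecke correspondences away from $S$. For $p\in\Sigma$ we call the whole special fibre supersingular.

**(C2)** Hecke correspondences away from $S$ extend to finite flat correspondences, étale away from the cusps.

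**(C3)** The completion along the supersingular locus is, Hecke-equivariantly, an étale quotient
$$G'(\mathbb Q)\backslash\big(\mathfrak M\times G'(\mathbb A_f^p)/U^p\big).$$
Here $\mathfrak M$ is the normalized Lubin–Tate ($p\notin\Sigma$) or Drinfeld ($p\in\Sigma$) formal scheme of level $n$. The action of $G'_p$ is proper, commutes with $O_p^\times$, preserves labels, and is continuous on the generic fibre.

For large $K$ the minimal desingularization is semistable [Liu]. Make one more ramified quadratic extension and resolve again. This inserts a *new* component at each node. Call the result $\mathcal X/O_K$, and let $\varpi$ be a uniformizer. Its components are smooth, and each node joins an old component to a new one. In particular the ordinary components are pairwise disjoint.

These operations are canonical and commute with étale base change and completion. So (C2) and (C3) hold for $\mathcal X$, with a modified formal scheme that we still call $\mathfrak M$. Since $U^p$ is neat, each supersingular component of $\mathcal X$ lifts isomorphically to $\mathfrak M$.

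Let $\mathfrak M^\circ$ be the complement of the ordinary branches in $\mathfrak M$. It is $\varpi$-adic and normal, so its affine rings are the rings of power-bounded functions on affinoids. Continuity therefore gives:

**(C4)** For any $e$, an open subgroup of $G'_p$ acts trivially modulo $\varpi^e$ on any given quasi-compact open subset of $\mathfrak M^\circ$.

Let $E\subset\mathcal X$ be the union of the new components. Define $\mathcal Y$ by blowing up, in $\mathcal X^3$, the product of the three ideals of $\mathrm{pr}_i^{-1}E\cap\mathrm{pr}_j^{-1}E$.

At a triple of nodes $u_iv_i=\varpi$, with $E=\{u_i=0\}$, a typical chart has coordinates
$$u_1,\quad u_2/u_1,\quad u_3/u_2,\quad v_3,$$
whose product is $\varpi$. The charts at other points are simpler. So $\mathcal Y$ is regular. Its special fibre has one smooth component $Y_C$ for each triple $C$ of components, and $Y_C$ is birational to $C_1\times C_2\times C_3$. The diagonal lifts to a closed subscheme $\bar\Delta\cong\mathcal X$, and the Hecke correspondences remain finite flat.

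Let $\mathfrak Y\to\mathfrak M^3$ be the same blow-up, with diagonal $\tilde\Delta$. Since $\varpi u_j/u_i=u_jv_i$, (C4) also holds for $\mathfrak Y$ over $(\mathfrak M^\circ)^3$.

For $b\in G_p'^3$, let $\tilde\Delta_b$ be the preimage of $\tilde\Delta$ under the automorphism $(b,x_p)$. It depends only on the class of $b$ in $G'_p\backslash G_p'^3$. By (C3), the pull-back of $ax\bar\Delta$ to the copy of $\mathfrak Y$ indexed by $h$ is
$$\sum_ga(g)\sum_{\gamma\in G'(\mathbb Q)\backslash G'(\mathbb Q)^3} 1_{\mathcal D}(\gamma hx^pg)\,\tilde\Delta_\gamma .\tag{4.2}$$
When $a$ is a double coset, (4.2) also holds for structure sheaves, as a direct sum, because the correspondences are étale here.

Choose a vertical cycle $V$ with $\mathbf t\bar\Delta+V$ flat. Up to a constant factor,
$$I_p(m)=\sum_xf(x)\Big(\bar\Delta\cdot\mathbf t^2\mathsf T_mx\bar\Delta+V\cdot\mathbf t\,\mathsf T_mx\bar\Delta\Big).$$
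Proposition A thus follows from the next two lemmas.

**Lemma 4.2.** *The form $a\mapsto\bar\Delta\cdot ax\bar\Delta$ is negligible.*

*Proof.* **Support.** By (R2) and (C1), $\bar\Delta\cap ax\bar\Delta$ avoids the ordinary components. For the same reason, $\tilde\Delta\cap\tilde\Delta_b\subset\mathfrak M^\circ$ for every $b$.

This last intersection has empty generic fibre. A point of the generic fibre would give two self-quasi-isogenies of a formal module over a ring of characteristic zero, and by (R1) their actions on the Tate module would not commute. But the endomorphism algebra is commutative, since it acts faithfully by scalars on the Lie algebra. Hence the sheaves
$$\mathcal F_j(b)=\mathcal Tor_j(\mathcal O_{\tilde\Delta},\mathcal O_{\tilde\Delta_b})$$
are locally killed by a power of $\varpi$.

**Localizing the Euler characteristic.** The support of $\mathcal F_j(b)$ need not be quasi-compact, so we work one component at a time. Let $\mathcal F$ be a coherent sheaf on a thickening of the special fibre. For a component $C$, let $\mathcal F_C$ be the image of $\mathcal F$ in its stalk at the generic point of $C$. The kernel $\mathcal K$ and cokernel $\mathcal Q$ of $\mathcal F\to\bigoplus_C\mathcal F_C$ have discrete support. Put
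$$\chi_C(\mathcal F)=\chi(\mathcal F_C)+\sum_{y\in C}\frac{\operatorname{length}\mathcal K_y-\operatorname{length}\mathcal Q_y}{\#\{\text{components through }y\}} .$$
On $\mathcal X$ we have $\chi=\sum_C\chi_C$. Each $\chi_C$ is additive for direct sums, and for supersingular $C$ it can be computed near a lift $\tilde C\subset\mathfrak M$. By (4.2), our form is therefore a finite sum of forms (4.1), with
$$F(b)=\sum_j(-1)^j\chi_{\tilde C}(\mathcal F_j(b)).$$
Properness of the action shows that $F$ has compact support modulo $G'_p$.

**Local constancy** (compare [Mi]). Take a quasi-compact open $\mathcal V\subset\mathfrak M^\circ$ containing $\tilde C\cap\mathfrak M^\circ$. Choose $e\ge1$ such that $\varpi^e$ kills $\mathcal F_0(b)$ on $\mathcal V$. It then kills every $\mathcal F_j(b)$.

For $b'$ near $b$, (C4) shows that $\tilde\Delta_{b'}$ and $\tilde\Delta_b$ agree modulo $\varpi^{2e}$ over $\mathcal V^3$. By Nakayama's lemma, $\varpi^e$ also kills every $\mathcal F_j(b')$.

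Put $\mathcal C=\mathcal O_{\tilde\Delta}\otimes^{\mathbb L}\mathcal O_{\tilde\Delta_b}$. The universal coefficient sequence gives
$$\mathcal F_j(b)=\operatorname{im}\big(H_j(\mathcal C\otimes^{\mathbb L}O_K/\varpi^{2e})\to H_j(\mathcal C\otimes^{\mathbb L}O_K/\varpi^{e})\big),$$
because the transition map on the term $\mathcal F_{j-1}(b)$ is multiplication by $\varpi^e$. All the formal schemes are $O_K$-flat, so the right side depends only on their reductions modulo $\varpi^{2e}$. Hence $\mathcal F_j(b')\cong\mathcal F_j(b)$ on $\mathcal V$, and $F(b')=F(b)$. Lemma 4.1 now applies. ∎

**Lemma 4.3.** *For every vertical surface $W$, the form $a\mapsto W\cdot\mathbf tax\bar\Delta$ is negligible.*

*Proof.* We may take $W$ to be a divisor on some $Y_C$. Only its class in $\operatorname{Pic}Y_C$ matters.

*All $C_i$ supersingular.* Lift $W$ to $\tilde W\subset\mathfrak Y$. By (C4), an open subgroup fixes each $\tilde C_i$ pointwise, so it fixes $\tilde W$. Thus $F(b)=\tilde W\cdot\tilde\Delta_b$ is locally constant, with compact support modulo $G'_p$. Apply (4.2) and Lemma 4.1.

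*Some, but not all, $C_i$ ordinary.* The Cartier divisor $Y_C$ contains no generic point of the special fibre of $\bar\Delta$, so it misses $\bar\Delta$. Hecke correspondences preserve the types of the $C_i$. Hence the form is zero.

*All $C_i$ ordinary.* By the charts and the theorem of the cube, $\operatorname{Pic}Y_C$ is generated by:

- pull-backs from $C_i\times C_j$;
- exceptional divisors over $\text{node}\times\text{node}\times C_k$, in some order;
- exceptional divisors over triples of nodes.

We have $\mathsf T_\ell C_k=(\ell+1)C_k$, since $\mathsf T_\ell$ preserves labels and connected components. So $t$, acting in the remaining factor $k$, kills the classes of the first two kinds. A divisor of the third kind lifts to $\mathfrak Y$ and has open stabilizer, because every node lies on a supersingular component. It is treated as in the first case. ∎

## 5. The Eisenstein series and the good primes

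Let $\mathbb B_p=B_p$ and $\mathbb B_\infty=\mathbb H$. The Weil index of $\mathbb B_v$ is $\varepsilon_v$. Define $\Phi_v\in\mathcal S(\mathbb B_v^3)$ to be the Gaussian at $\infty$, $f_p$ for $p\in S$, and $1_{O_p^3}$ otherwise. Let $O_T(\Phi_v)$ be the density at $T$ of the push-forward of $\Phi_v(b)\,db$ under $b\mapsto T(b)$, in the coordinates $T_{ii},2T_{ij}$.

Let $\mathrm I_v(s)$ consist of the functions on $\mathrm{GSp}_6(\mathbb Q_v)$ that transform under the Siegel parabolic by $|\det A|^{2+s}|\nu|^{-3-3s/2}$. Here $A$ is the upper left block and $\nu$ is the similitude factor. The Weil representation $\omega$ gives $F_v\in\mathrm I_v(0)$ with $F_v(g)=\omega(g)\Phi_v(0)$ on $\mathrm{Sp}_6$.

For $v\notin S$, extend $F_v$ to the standard section. For $p\in S$, the function $T\mapsto O_T(f_p)$ is locally constant and compactly supported. Hence $F_p$ is supported on the big cell, and $F_p(wn(\beta))$ has compact support in $\beta$. Extend $F_p$ so that $F_p(wn(\beta),s)$ is **independent of $s$**.

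The resulting Eisenstein series $E(\tau,s)$, of genus 3 and weight 2, is holomorphic at $s=0$. Only the big cell contributes, so
$$E(\tau,s)=\sum_TW_{T,\infty}(\tau,s)\prod_pW_{T,p}(s),$$
where the Whittaker integrals use the measure $\prod_{i\le j}d\beta_{ij}$.

By Fourier inversion, $W_{T,p}(0)=\varepsilon_pO_T(\Phi_p)$. For $p\in S$ this holds for all $s$. So only nonsingular $T$ with diagonal prime to $N$ occur. Similarly $W_{T,\infty}(\tau,0)=-16\pi^4q^T$ for $T>0$, and it is zero otherwise. Here $16\pi^4=4\pi^2\cdot4\pi\cdot\pi$ is the volume of a fibre of $T$ on $\mathbb H^3$. Define
$$\mathcal E(\tau)=\partial_sE(\operatorname{diag}(\tau_1,\tau_2,\tau_3),0)=\sum_m\mathcal E_m(v)q^m.$$

For $b=\left(\begin{smallmatrix}\alpha&\beta\\ \gamma&\delta\end{smallmatrix}\right)\in M_2(\mathbb R)$, and $z,z'\in\mathfrak h$ with imaginary parts $y,y'$, Kudla's Green function is
$$\xi(b,v)=\int_1^\infty e^{-4\pi vru}\frac{du}u,\qquad r=\frac{|z(\gamma z'+\delta)-(\alpha z'+\beta)|^2}{4yy'} .$$
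We quote the two local arithmetic Siegel–Weil formulas.

**(D1)** [GKe; LZ, Theorem 1.2.1]. Let $p\notin S$, and let $T\in\operatorname{Sym}_3(\mathbb Z_p)$ be nonsingular and not represented by $M_2(\mathbb Q_p)$. Let $e_p(T)$ be the length of the locus, in the deformation space of a pair of supersingular formal groups, to which three isogenies with moment matrix $T$ lift. Then
$$W'_{T,p}(0)=(1-p^{-2})^2e_p(T)\log p.$$

**(D2)** [BY, Theorem 1.4, whose measure is $2^{3/2}$ times ours]. For regular $b\in M_2(\mathbb R)^3$ and $T=T(b)$,
$$W'_{T,\infty}(\tau,0)=-8\pi^4q^T\int_{\mathfrak h^2}\xi(b_1,v_1)*\xi(b_2,v_2)*\xi(b_3,v_3).$$

We also need a counting formula. Let $A$ be $B$, or the definite algebra differing from $B$ at $\infty$ and at one prime $p\notin S$. In the second case, replace $U_p$ and $\Phi_p$ using the maximal order of $A_p$. Call the resulting finite-adelic data $O_A,U_A,\Phi_A$.

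For nonsingular $T$ represented by $A$, consider triples $(h,h',b)$ with $h,h'\in A_f^1/U_A^1$, $b\in A^3$ and $T(b)=T$. Let $\mathcal N(T)$ be the sum of $\Phi_A(h^{-1}bh')$ over their $A^1\times A^1$-orbits.

**Lemma 5.1.** *We have $\mathcal N(T)=e\,O_T(\Phi_A)/(2\operatorname{vol}(U_A^1)^2)$, where $e=2$ if $A=B$ and $e=1$ otherwise.*

*Proof.* The group $\mathrm{SO}=\mathrm{SO}(A)$ acts simply transitively on $\{T(b)=T\}$. So $O_T$ is an integral over $\mathrm{SO}(\mathbb A_f)$ against a gauge form. Its pull-back to $\mathrm{Spin}=A^1\times A^1$ is $\pm2$ times the product form. Indeed, this constant can be computed over $\mathbb C$, hence for $\mathbb H$, where both groups have volume $16\pi^4$ and the map is a double cover.

Let $\mathcal K$ be the image of $\{(k,k')\in(\hat O_A^\times)^2:Q(k)=Q(k')\}$. It fixes $\Phi_A$. At each prime $p$, the image of $(O_{A,p}^1)^2$ has volume $\frac12|2|_p\operatorname{vol}(O^1_{A,p})^2$ and index $2/|2|_p$ in $\mathcal K_p$. So $\operatorname{vol}\mathcal K=\operatorname{vol}(\hat O_A^1)^2$.

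The stabilizer of $b$ in $\mathrm{Spin}$ is $\pm1$. Therefore
$$\mathcal N(T)=\frac1{2\operatorname{vol}(U_A^1)^2}\sum_{b\bmod \mathrm{Spin}(\mathbb Q)}\int_{\mathrm{Spin}(\mathbb A_f)}\Phi_A(h^{-1}b)\,dh .$$
The spinor norm identifies the set of orbits of $b$ with $Q(A^\times)/\mathbb Q^{\times2}$. It identifies $\mathrm{Spin}(\mathbb A_f)\backslash\mathrm{SO}(\mathbb A_f)/\mathcal K$ with $\mathbb Q_{>0}/\mathbb Q^{\times2}$. The map between these sets is $e$-to-one, so the sum equals $e\,O_T(\Phi_A)$. ∎

Put $\Gamma=B^1\cap U$ and $Y=\Gamma\backslash\mathfrak h$. For $n\ne0$ define
$$\xi_i(n,v)=\sum_{b\in O,\ b\equiv x_i\ (N),\ Q(b)=n}\xi(b,v).$$
This is a Green function for $Z_i(n)$ on $Y\times Y$. Correspondences with negative index are zero.

**Lemma 5.2.** *With intersection numbers taken on the smooth model over $\mathbb Z[1/N]$,*
$$-M^2\mathcal E_m(v)=\sum_{p\notin S}(\bar\Delta\cdot\mathsf T_mf\bar\Delta)_p\log p+\frac{c_N^2}2\sum_xf(x)\int_{Y^2}\xi_1*\xi_2*\xi_3,\tag{5.1}$$
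*where $\xi_i=\xi_i(m_i,v_i)$.*

*Proof.* Since $\prod\varepsilon_v=-1$, each nonsingular $T$ fails to be represented by some $\mathbb B_v$. It contributes to $\mathcal E$ only if this happens at exactly one place, and that place is not in $S$. Then $T$ is represented by the corresponding algebra $A$.

On the geometric side, bi-invariance of $f$ shows that all $c_N^2$ pairs of connected components contribute equally.

*The place $\infty$.* Unfold the integral; absolute convergence is checked in §6, Step 3. The contribution of $T$ is $\frac12c_N^2\mathcal N(T)$ times the integral in (D2). By Lemma 5.1, (D2) and (3.1), this is $-M^2$ times the contribution of $T$ to $\mathcal E_m$.

*A prime $p\notin S$.* By the projection formula, $(\bar\Delta\cdot\mathsf T_mx\bar\Delta)_p$ is the triple intersection number of the closures of the $Z_i(m_i)$. These meet only at pairs of supersingular points, by §3. There their branches are the deformation loci of isogenies. So $T$ contributes $c_N^2\mathcal N(T)e_p(T)\log p$.

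For integral $T$ we have $O_T(\Phi_{A,p})=\operatorname{vol}\mathrm{SO}(A_p)=2\operatorname{vol}(O_{A,p}^1)^2$. The contribution is therefore
$$\frac{c_N^2}{\operatorname{vol}(U^1)^2}\,O_T(\Phi_f^p)\,(1-p^{-2})^2e_p(T)\log p .$$
Now apply (D1) and (3.1). ∎

## 6. The archimedean place: proof of Proposition B

Counting factorizations in $O$ gives
$$\mathsf T_\ell\,\xi_i(n,v)=\xi_i(\ell n,v/\ell)+\ell\,\xi_i(n/\ell,\ell v),$$
whether $\mathsf T_\ell$ acts on $z$ or on $z'$. The correspondences $\mathsf T_n$ satisfy the same recursion. It is also the formula for the classical Hecke operator on Fourier coefficients.

So applying $\mathbf t^2$ to (5.1) turns the finite terms into $I_p(m)$ and replaces each $\xi_i$ by $t^2\xi_i$. It remains to compare the archimedean term with $I_\infty(m)$.

For Green functions $g_i$ with divisors $D_i$ and curvatures $\omega_i=dd^cg_i+\delta_{D_i}$, recall that
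$$\int g_1*g_2*g_3=\int g_1\omega_2\omega_3+\int_{D_1}g_2\omega_3+\sum_{D_1\cdot D_2}g_3.\tag{6.1}$$

**Step 1: the height.** Let $\bar Y$ be the compactification of $Y$. The class of $tZ_i(n)$ on $\bar Y^2$ lies in $H^1\otimes H^1$. Choose a Green function $g_i'(n)$ for it whose curvature is a sum of products of harmonic 1-forms in $z$ and in $z'$. Put $g_i(n)=t_zg_i'(n)$, and call its curvature $\omega_i(n)$. Do the same on the other pairs of components.

Integrate $g'_1(z_1,z')*g'_2(z_2,z')*g'_3(z_3,z')$ over $z'$. The result is a Green current for $\mathbf t\,\mathsf T_mx\Delta$. Its curvature is zero, because a product of three 1-forms in $z'$ vanishes. The projection formula for star products ([GiS]; compare [Z1, §2.3]) gives
$$I_\infty(m)=\frac{c_N^2}2\sum_xf(x)\int_{\bar Y^2}g_1(m_1)*g_2(m_2)*g_3(m_3).\tag{6.2}$$

**Step 2: the difference of Green functions.** The function $\eta_i(n,v)=t^2\xi_i(n,v)-g_i(n)$ is smooth on $Y^2$. Let $G$ be the Arakelov Green function of $\bar Y$, with singularity $-\log|z-w|^2$, and put $k=t_zt_wG$. Let $\Box$ be the hyperbolic Laplacian in the first variable.

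Apply Green's formula to $t\xi_i(\cdot,z')$, and then apply $t_z$, which kills the constant of integration. With $dw$ the hyperbolic measure, we obtain
$$\eta_i(n,v)(z,z')=-\frac1{4\pi}\int_Yk(z,w)\,\Box\xi_i(n,v)(w,z')\,dw .\tag{6.3}$$
Here $\Box\xi_i$ denotes the smooth part.

If $Q(b)=n$, then $\Box F(r)=(r(r+n)F')'$ for any function $F$. Hence
$$\Box\xi(b,v)\,q^n=(4\pi v(r+n)-1)e^{-4\pi vr}q^n=-2i\,\partial_\tau\big(ve^{-4\pi vr}q^n\big).$$
Siegel's theta function $\vartheta_i(\tau)=v\sum_{b\equiv x_i}e^{-4\pi vr}q^{Q(b)}$ has weight zero. Summing (6.3) over $n$ gives
$$\eta_i(\tau):=\sum_n\eta_i(n,v)q^n=\frac i{2\pi}\,\partial_\tau\int_Yk(z,w)\vartheta_i(\tau;w,z')\,dw .\tag{6.4}$$
This is the $\tau$-derivative of a weight zero function of moderate growth. By Stokes' theorem, **$\eta_i(\tau)$ is orthogonal to every holomorphic cusp form of weight two.**

**Step 3: estimates at the cusps.** If $Y$ is compact, all the convergence statements below are immediate. So let $B=M_2(\mathbb Q)$.

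Cover $Y^2$ by products of Siegel sets at pairs of cusps $(c,c')$. Call such a pair *$i$-remote* if no $b\equiv x_i\pmod N$ carries $c'$ to $c$. By (R2), **every pair is $i$-remote for some $i$.**

In coordinates at $(c,c')$,
$$Q(b)+2r\asymp\alpha^2y'/y+\beta^2/(yy')+\gamma^2yy'+\delta^2y/y' .$$
Terms with $\gamma\ne0$ decrease rapidly. Terms with $\gamma=0$ have $\alpha\delta\neq0$, and they are absent at an $i$-remote pair. So $\vartheta_i$, $\Box\xi_i$ and the curvature of $\xi_i$ satisfy, for some $C$ and all $A$, the bounds
$$O\big((yy')^C\min(y/y',y'/y)^A\big)\ \text{everywhere},\qquad O\big((yy')^{-A}\big)\ \text{at }i\text{-remote pairs}.\tag{6.5}$$
The same holds for their invariant derivatives. It also holds for their generating series in $\tau$ with termwise absolute values, with constants polynomial in $v+v^{-1}$.

At an $i$-remote pair, $\xi_i$ itself decreases rapidly outside a compact set. Elsewhere its integrals over unit balls grow polynomially. So does its restriction to an end of $Z_j$ for $j\ne i$: such an end is an affine graph along which each relevant $r$ is $\gg(yy')^{-1}$. These bounds give the absolute convergence used in Lemma 5.2.

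Next consider $k$. Write $y''$ for the height of $w$ in a cusp. Outside a compact set, $k(z,w)=O(e^{-\kappa(y+y'')})$ for some $\kappa>0$, unless $z$ and $w$ lie in the same cusp with $y\asymp y''$. To see this, note that $\mathsf T_\ell$ preserves each cusp and multiplies heights by $\ell^{\pm1}$, and that $t_zt_w$ kills functions of one variable. This handles the smooth part of $G$. Its logarithmic part is a multiple of $\min(y,y'')$, up to an error exponentially small in $|y-y''|$, and is handled in the same way.

Moreover $\int|k(z,w)|\,dw$ grows polynomially in $y$. So convolution with $k$ preserves (6.5), and $\eta_i(n,v)$ and $\eta_i(\tau)$ satisfy (6.5). The Laplacian of $\eta_i(n,v)$ in either variable is $t^2\Box\xi_i$. Interior elliptic estimates therefore give (6.5) for the derivatives of $\eta_i(n,v)$ as well.

Finally, $g_i=t^2\xi_i-\eta_i$ decreases rapidly at $i$-remote pairs. The forms $\omega_i(n)$ lie in a fixed finite-dimensional space of rapidly decreasing forms, and they grow polynomially in $n$.

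**Step 4: conclusion.** Let $\theta_i$ be the curvature of $t^2\xi_i$. For each $m$ we claim
$$\int t^2\xi_1*t^2\xi_2*t^2\xi_3-\int g_1*g_2*g_3=\int_{Y^2}\big(\eta_1\theta_2\theta_3+\omega_1\eta_2\theta_3+\omega_1\omega_2\eta_3\big).\tag{6.6}$$
On a compact surface this is the usual formula for changing Green functions.

In general, multiply the $\eta_i$ by cutoff functions with bounded invariant derivatives, apply that formula on $\bar Y^2$, and let the cutoffs tend to 1. At each pair of cusps, one factor decreases rapidly and the others grow polynomially, in mean for the $g_i$. So dominated convergence applies to (6.1) and to the right side of (6.6). A boundary point of $D_1\cdot D_2$ is a 3-remote pair, where $g_3$ vanishes. This proves (6.6).

Now multiply (6.6) by $q^m$, sum over $m$, and pair with $\varphi_\sigma$. Step 3 and the rapid decay of $\varphi_\sigma$ justify Fubini's theorem. In each of the three terms, integrate first over the variable $\tau_i$ that belongs to $\eta_i$. The result is zero by Step 2. With (5.1) and (6.2), this proves Proposition B. ∎

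## 7. The zeta integral: proof of Proposition C

Let $\mathbf G\subset\mathrm{GSp}_6$ be the group of triples in $\mathrm{GL}_2^3$ with equal determinants, and let $Z$ be the scalars. Let $\mathsf N\subset\mathrm{SL}_2$ be the upper unipotent group, and let $\mathsf N_0\subset\mathsf N^3$ be the subgroup whose entries sum to zero. Put $d(\nu)=\operatorname{diag}(\nu,1)$.

Give $\mathbf G=\mathrm{SL}_2^3\cdot\{d(\nu)\}$ the product measure. Then $Z(\mathbb A)\mathbf G(\mathbb Q)\backslash\mathbf G(\mathbb A)$ has its Tamagawa volume, which is 2.

The form $\varphi_\sigma$ comes from a vector in $\sigma$ that is spherical outside $S$. Its Kirillov functions are $1_{\mathbb Z_p^\times}$ for $p\in S$, and $\nu e^{-2\pi\nu}1_{\nu>0}$ at infinity. Let $W=\prod W_v$ be its Whittaker function. Both this vector and $E$ are invariant under $d(\hat{\mathbb Z}^\times)$. So their adelic pairing is twice the classical one.

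**(E) Garrett's integral** [Ga, PR, Ik].
$$2\,(E(\cdot,s),\varphi_\sigma)=\prod_vZ_v(s),\qquad Z_v(s)=\int_{Z\mathsf N_0\backslash\mathbf G(\mathbb Q_v)}F_v(\delta g,s)\overline{W_v(g)}\,dg .$$
The local integrals converge absolutely near $s=0$. For $p\notin S$,
$$Z_p(s)=\frac{L_p(\frac{s+1}2,\sigma)}{\zeta_p(2)^3\,\zeta_p(s+2)\,\zeta_p(2s+2)} .$$

Here $\delta$ represents the open orbit. We take it to be a linear change of variables followed by the Weyl element in one variable. Then for $g\in\mathrm{SL}_2^3$,
$$F_v(\delta\,d(\nu)g)=\varepsilon_v|\nu|\int_{\mathbb B_v}\omega(g)\Phi_v(y,y,y)\,dy.\tag{7.1}$$

The local computation below is a form of Ichino's [Ic]. We give it in full to fix the constants. For one factor, put
$$\theta(\phi,W)=\int_{\mathsf N\backslash\mathrm{SL}_2}\omega(g)\phi(1)\,\overline{W(g)}\,dg.$$

**Lemma 7.1.** *Let $\phi\in C_c^\infty(B_p^\times)$, let $W$ lie in the Whittaker model of $\sigma_{i,p}$, and let $\Theta$ be the character of its transfer to $B_p^\times$. Then*
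$$\theta(\phi,W)=\int_{B_p}h(y)\Theta(y)\,dy,\qquad h(y)=\phi(y)\,\overline{W(d(Q(y)))}\,|Q(y)|^{-1}.$$

*Proof.* Let $j$ be the Bessel function of $\sigma_{i,p}$ [Co]. It is locally constant on the big cell and $\psi$-equivariant on both sides. For $g$ in that cell, $j(d(\nu)g\,d(\nu')^{-1})$ is the kernel of $g$ acting on $C_c^\infty(\mathbb Q_p^\times)$ in the Kirillov model. Unitarity gives $\overline{j(g)}=j(g^{-1})$. Define
$$D(\Xi)=\int_{\mathbb Q_p^\times}\Big(\iint\Xi(u,\nu)\,\psi(au)\,j\begin{pmatrix}0&-a\nu\\ a^{-1}&0\end{pmatrix}du\,d\nu\Big)d^\times a .$$

In $\theta$, use the coordinates $g=\operatorname{diag}(a,a^{-1})\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)n(\beta)$. Then $dg=|a|^{-2}d^\times a\,d\beta$, and
$$\omega(g)\phi(1)=\varepsilon_p|a|^2\int\phi(y)\,\psi(\beta Q(y)+a\operatorname{tr}y)\,dy .$$
Integrating over $\beta$ gives $\theta(\phi,W)=\varepsilon_pD(\Xi_h)$, where $\Xi_h$ is the push-forward of $h\,dy$ under $(\operatorname{tr},Q)$.

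Every $\Xi\in C_c^\infty(\mathbb Q_p\times\mathbb Q_p^\times)$ is the push-forward of a test function $h'$ on $\mathrm{GL}_2(\mathbb Q_p)$ supported where the lower left entry is a unit. Compute the trace of $h'$ by integrating its Kirillov kernel along the diagonal. The Bruhat decomposition of $d(\nu)y\,d(\nu)^{-1}$ shows that this trace is $D(\Xi)$. Hence
$$D(\Xi)=\iint\Xi\,\Theta_{\sigma_{i,p}}\,du\,d\nu ,\tag{7.2}$$
where the character is viewed as a locally integrable function of trace and determinant.

The function $\Xi_h$ is compactly supported. It is bounded, because a nondegenerate ternary quadratic form pushes a test function forward to a bounded one. Averaging $\Xi_h$ in $u$ over balls of radius $1/R$ makes it locally constant, and truncates the integral $D$ to $|a|\le R$. Letting $R\to\infty$ extends (7.2) to $\Xi_h$. Finally, $\Theta=\varepsilon_p\Theta_{\sigma_{i,p}}$ by the Jacquet–Langlands identity. ∎

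Now take $\Phi_v=\phi_1\otimes\phi_2\otimes\phi_3$. Write elements of $\mathbf G$ as $g\,d(\nu)$, and insert (7.1) into $Z_v(0)$. By Fourier inversion, integration over $\mathsf N_0\backslash\mathsf N^3$ restricts $y$ to $Q(y)=\nu$. For such $y$ we have
$$\omega(d(\nu)^{-1}g\,d(\nu))\phi_i(y)=\omega(g)\phi_i^y(1),\qquad \phi_i^y=\phi_i(y\,\cdot).$$
We obtain
$$Z_v(0)=\varepsilon_v\int_{\mathbb Q_v^\times\backslash\mathbb B_v^\times}\prod_{i=1}^3\Big(|Q(y)|\ \theta\big(\phi_i^y,\,W_i(\cdot\,d(Q(y)))\big)\Big)dy .$$
The interchange of integrals is valid. With absolute values inserted, each factor is $O(\|y\|^{-1+\epsilon})$ on a fibre of $Q$, and $\|y\|^{-3+3\epsilon}$ is integrable there.

For $p\in S$, Lemma 7.1 identifies the $i$-th factor with $\int\phi_i(y')\Theta_i(y^{-1}y')\,dy'$. By linearity,
$$Z_p(0)=\varepsilon_p\operatorname{vol}(U_p)^3J_p(f_p).$$
At infinity each factor equals $2\pi\int_0^\infty ae^{-4\pi a^2}da=\frac14$. So $Z_\infty(0)=-4\pi^2/64$.

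Since $L(\frac12,\sigma)=0$ and $\prod_p\varepsilon_p=1$, differentiating (E) gives
$$(\mathcal E,\varphi_\sigma)=-\frac{\pi^2\mu^3}{64\,\zeta^S(2)^5}\,(L^S)'(\tfrac12,\sigma)\prod_{p\in S}J_p(f_p).$$

By the Rankin–Selberg method, the mean of $v^2|\sum a_nq^n|^2$ for a weight two cusp form is $(4\pi)^{-2}\operatorname{Res}_{s=2}\sum|a_n|^2n^{-s}$. Hence
$$(\varphi_\sigma,\varphi_\sigma)=\Big(\frac{\rho}{16\pi^2\zeta^S(2)}\Big)^3L^S(1,\mathrm{Ad}).$$
Divide and use (3.1). This proves Proposition C, and completes the proof of Theorem 1. ∎

## 8. Proofs of the corollaries

*Corollary 2.* Let $S$ be the set of primes dividing $N$, and let $f$ be the unit element. For $p\in S$ we have $\varepsilon_p=-\prod_ia_p(F_i)$, and
$$L_p(\tfrac12,\sigma)=(1+\varepsilon_pp^{-2})^{-1}(1+\varepsilon_pp^{-1})^{-2},\qquad L_p(1,\mathrm{Ad})=\zeta_p(2)^3 .$$

If $\varepsilon_p=-1$, the integrand of $J_p$ is 1, so $J_p=2(1-p^{-2})/(p-1)$.

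If $\varepsilon_p=1$, each Iwahori matrix coefficient equals $(-p)^{-l}$ on an affine Weyl element of length $l$. The Atkin–Lehner element acts trivially on the product of the three new vectors. Summing over double cosets gives
$$J_p=2\,\frac{1-p^{-2}}{p+1}\cdot\frac{1-p^{-2}}{1+p^{-2}} .$$

In both cases
$$\frac{J_p\,L_p(1,\mathrm{Ad})}{\zeta_p(2)\,L_p(\frac12,\sigma)}=\frac{2(p+\varepsilon_p)}{p^2}.$$
Since $M_U=\frac1{12}\prod_{p\mid N}(p+\varepsilon_p)$, Theorem 1 becomes
$$\langle\Delta_\sigma,\Delta_\sigma\rangle=\frac{2^{k+1}\pi^4}{N^2}\,\frac{L'(\frac12,\sigma)}{L(1,\mathrm{Ad})}.$$
Now use the classical formula $\|\omega_i\|^2=N\,L(1,\sigma_i,\mathrm{Ad})/\pi$. ∎

*Corollary 3.* For small $U_p$, the value of $J_p$ on the unit element is nonzero, by the proof of Lemma 3.2. This gives the equivalence.

For elliptic curves, a simple zero forces the sign to be $-1$. By modularity and Faltings' isogeny theorem, the $\sigma$-part of $h^1(X_U)^{\otimes3}$ is a sum of copies of $h^1(E_1)\otimes h^1(E_2)\otimes h^1(E_3)$. The nonzero class $\Delta_\sigma$ has a nonzero component in one of them. ∎
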